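\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Cr}{C^*_{\mathrm r}\Gamma}
\newcommand{\tX}{\widetilde X}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tx}{\tilde x}

\begin{document}

\title[The Novikov conjecture and maps to spheres]{The Novikov conjecture, almost invariant maps to spheres and Hilbert-Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

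\begin{abstract}
We give a short proof of the theorem of Gong, Wu and Yu that the rational strong Novikov conjecture holds for groups acting properly and isometrically on admissible Hilbert-Hadamard spaces. A center of mass construction, a partition of unity and the Hopf trace formula produce almost invariant maps of degree one from finite-dimensional cycles to spheres. Ordinary $K$-theory then shows that such maps force the assembly map to be rationally injective. No $C^*$-algebra is attached to the infinite-dimensional space, and equivariant $KK$-theory is not used. The argument needs neither admissibility nor an action: it applies to every countable group that coarsely embeds into a Hilbert-Hadamard space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Novikov conjecture predicts that homotopy equivalent closed oriented manifolds have the same higher signatures. For manifolds with fundamental group $\Gamma$, it is a consequence of the \emph{rational strong Novikov conjecture} for $\Gamma$, that is, of the injectivity of the assembly map
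\begin{equation}\label{eq:assembly}
\mu\colon K_*(B\Gamma)\otimes\Q\longrightarrow K_*(\Cr)\otimes\Q .
\end{equation}
Here $K_*(B\Gamma)$ is $K$-homology with compact supports and $\Cr$ is the reduced group $C^*$-algebra. Geometric hypotheses known to imply injectivity include:
\begin{enumerate}
\item a proper isometric action on a Hadamard manifold \cite{Kas88};
\item a proper isometric action on a Hilbert space \cite{HK01};
\item a coarse embedding into a Hilbert space \cite{Yu00,STY02}, or into a Banach space with property (H) \cite{KY12}.
\end{enumerate}
Gong, Wu and Yu found a common extension of the first two cases and applied it to groups of volume preserving diffeomorphisms. The purpose of this paper is to give a simpler proof of their theorem.

\begin{thm}[{\cite[Theorem~1.1]{GWY21}}]\label{thm:main}
Let $\Gamma$ be a countable discrete group with a proper isometric action on an admissible Hilbert-Hadamard space. Then the map \eqref{eq:assembly} is injective.
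\end{thm}

A \emph{Hilbert-Hadamard space} is a complete CAT(0) space $M$ whose tangent cones embed isometrically into Hilbert spaces. It is \emph{admissible} if it is the closure of an increasing union of closed convex subsets isometric to finite-dimensional Riemannian manifolds. An action is \emph{proper} if $d(y,gy)\to\infty$ as $g\to\infty$, for $y\in M$.

Our proof uses only the distances between points of an orbit. For a map $\varphi\colon\Gamma\to M$, put
\[
\ell_+(g)=\sup_{h\in\Gamma}d(\varphi(h),\varphi(hg)),\qquad
\ell_-(g)=\inf_{h\in\Gamma}d(\varphi(h),\varphi(hg)).
\]
The map $\varphi$ is a \emph{coarse embedding} if $\ell_+(g)<\infty$ for all $g$ and $\ell_-(g)\to\infty$ as $g\to\infty$. We obtain the following stronger statement at no extra cost.

\begin{thm}\label{thm:coarse}
Let $\Gamma$ be a countable discrete group that coarsely embeds into a Hilbert-Hadamard space, admissible or not. Then the map \eqref{eq:assembly} is injective.
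\end{thm}

The proof in \cite{GWY21} builds a $C^*$-algebra $\mathcal A(M)$ and partly computes its $K$-theory; this is where admissibility is needed. It then enlarges $M$ to a continuum product in order to deform the action. It concludes with the Baum-Connes isomorphism for proper coefficient algebras \cite{GHT00} and $KK$-theory with real coefficients \cite{AAS20}. Luo and Tian \cite{LT26} have shown how to dispense with real coefficients. The method has been extended to admissible continuous fields \cite{GWXY23} and to the equivariant coarse setting \cite{GWWY24}. Tian and Yu \cite{TY26} treat groups that coarsely embed into the principal examples of \cite{GWY21} by way of Banach spaces, again with a proper algebra and a deformation of actions. We use none of these constructions or results. To our knowledge, the admissibility hypothesis has not been removed before.

Our argument has three steps.
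\begin{enumerate}
\item The Hilbert-Hadamard space is used once, to center a finite set of points with real weights (Lemma~\ref{lem:center}). We record the outcome as a quadratic form on $\R^N$. The conditions we need are open and convex in the form, so a partition of unity gives a continuous family of forms. This yields maps to $S^N$ that are almost invariant on any prescribed finite part of $E\Gamma$.
\item An explicit simplicial chain turns such a map into one that is almost invariant everywhere. Its degree is the Lefschetz number of a simplex, namely one. Torsion in $\Gamma$ needs no separate treatment.
\item Composing with the Bott unitary on $S^N$ gives unitaries that asymptotically commute with $\Cr$. A single such sequence detects all of $K_*(B\Gamma)\otimes\Q$.
\end{enumerate}

Several of the ideas have earlier sources. Step (3) is a variant of the Lipschitz cohomology method of Connes, Gromov and Moscovici \cite{CGM93} (see also \cite{Dra04}), with a hypothesis modeled on the enlargeability of Gromov and Lawson \cite{GL83}. Passing to a sequence algebra is the device of \cite{CH90,HS06}, and rescaling a Bott element to make it almost invariant is familiar from \cite{HK01,GWY21}. For positive weights, Lemma~\ref{lem:center} is the classical center of mass argument, as used for spectral gaps in \cite{IN05}. What we believe to be new is the use of signed weights and varying quadratic forms in step (1), and their combination with the trace in step (2).

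After the background in Section~\ref{sec:prelim}, step (1) occupies Sections~\ref{sec:hhs} and~\ref{sec:norms}, step (2) Section~\ref{sec:cycles}, and step (3) Sections~\ref{sec:K} and~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is a countable discrete group. Chains, homology and cohomology have rational coefficients, and the $K$-theory of a locally compact space has compact supports.

\subsection{Cycles and maps to spheres}

For $E\Gamma$ we take Milnor's join. This is the contractible simplicial complex with vertex set $\Gamma\times\mathbb N$ in which a finite set of vertices spans a simplex when its second coordinates are distinct. Note that a closed simplex is disjoint from its translates by elements $g\ne1$. We put $B\Gamma=E\Gamma/\Gamma$.

Let $S^N$ be the unit sphere in $\R\oplus\R^N$, with base point $*=(1,0)$.

\begin{defn}
An \emph{$N$-cycle over $\Gamma$} is a pair $(\tZ,T)$, where $\tZ\to Z$ is a principal $\Gamma$-bundle over a finite $N$-dimensional CW complex and $T$ is the lift to $\tZ$ of a cellular $N$-cycle on $Z$. A continuous map $f\colon\tZ\to S^N$ is \emph{compactly supported} if it equals $*$ outside a compact set. Its \emph{degree} $\deg f\in\Q$ is then the value on $T$ of the pullback of the fundamental class in $H^N(S^N,*)$. For $F\subset\Gamma$ and $\varepsilon>0$, we call $f$ \emph{$(F,\varepsilon)$-invariant} if
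\[
\|f(g\zeta)-f(\zeta)\|\le\varepsilon\qquad\text{for all } g\in F,\ \zeta\in\tZ .
\]
\end{defn}

We need two maps whose Lipschitz constants do not depend on $N$. Let $\Sigma=\R^N\cup\{\infty\}$, and define $\kappa\colon\Sigma\to S^N$ by
\[
\kappa(v)=\Big(-\cos(\pi\|v\|),\ \sin(\pi\|v\|)\frac{v}{\|v\|}\Big)\quad\text{for }\|v\|\le1
\]
and $\kappa(v)=*$ otherwise. It is $\pi$-Lipschitz on $\R^N$, and we orient $\Sigma$ so that $\kappa$ has degree one. Next, for odd $N$, take anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_N$ in $\Mat_r(\C)$, where $r=2^{(N-1)/2}$. The \emph{Bott unitary}
\[
\beta(t,v)=t+i\sum_j v_j\gamma_j,\qquad (t,v)\in S^N,
\]
generates $K^1(S^N)$ \cite{ABS64}. It satisfies $\beta(*)=1$ and $\|\beta(p)-\beta(p')\|=\|p-p'\|$.

\subsection{$K$-theory}\label{sub:K}

We use the following standard facts; see \cite{Bla98}. Let $X$ and $Z$ be finite complexes. A class $z\in K_j(X)$ defines a slant product
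\[
K_i(C(X)\otimes D)\to K_{i+j}(D),\qquad \xi\mapsto\xi/z,
\]
which is natural in the $C^*$-algebra $D$ and is compatible with Morita equivalences and external products. The Chern character $\ch$ identifies rational $K$-theory and $K$-homology with cohomology and homology, respecting products and pairings. Under the K\"unneth isomorphism $H^*(X\times Z)=H^*(X)\otimes H^*(Z)$, the slant product with $z$ becomes $\pm(\ch z\otimes\id)$. All signs written as $\pm$ in such formulas depend only on parities of degrees.

Let $\tZ\to Z$ be a principal $\Gamma$-bundle. Then $C_0(\tZ)\rtimes_{\mathrm r}\Gamma$ is the algebra of compact operators on the Hilbert bundle over $Z$ formed by the $\ell^2$-spaces of the fibers (cf.\ \cite{Gre77}). Hence it is $C(Z)$-linearly Morita equivalent to $C(Z)$. The inclusion of $C_0(\tZ)$ induces the \emph{transfer} $K^*(\tZ)\to K^*(Z)$. For classes supported in an open set that embeds into $Z$, the transfer is extension by zero.

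\begin{constr}\label{constr:assembly}
Let $X\subset B\Gamma$ be a finite subcomplex with preimage $\tX\subset E\Gamma$. Choose continuous functions $\chi_1,\dots,\chi_l\ge 0$ on $X$ with $\sum\chi_i^2=1$, and sections $s_i$ of $\tX$ over their supports. For $\tx$ over $x\in\operatorname{supp}\chi_i$, write $\tx=g_i(\tx)s_i(x)$. The row vector
\[
w(\tx)=\big(\chi_1(x)g_1(\tx),\dots,\chi_l(x)g_l(\tx)\big)
\]
has entries in $\C\Gamma$ and satisfies $ww^*=1$ and $w(g\tx)=g\,w(\tx)$. Thus $e=w^*w$ is a projection in $\Mat_l(C(X)\otimes\Cr)$. It represents the Mishchenko bundle $\tX\times_\Gamma\Cr$, and the assembly map is given on $K_*(X)$ by
\[
\mu(z)=[e]/z .
\]
See \cite[Section~6]{Kas88}, and \cite{Lan15} for the comparison with the equivariant definition. We write $F_X\subset\Gamma$ for the finite set of values of the functions $g_i^{-1}g_j$.
\end{constr}

\subsection{Metric geometry}

Let $M$ be a Hilbert-Hadamard space and $o\in M$. Embed the tangent cone at $o$ isometrically into a real Hilbert space, with the tip at the origin. Let $\log_o y$ be the vector of length $d(o,y)$ in the direction of the geodesic from $o$ to $y$. The angle between two such vectors is the Alexandrov angle between the geodesics, which is at most the comparison angle. Therefore
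\begin{equation}\label{eq:log}
\|\log_o y-\log_o y'\|\le d(y,y').
\end{equation}
If $(o_t)_{t\in[0,1]}$ is the geodesic from $o$ to $y$, the first variation formula \cite[Corollary~II.3.6]{BH99} gives
\begin{equation}\label{eq:variation}
\frac{d}{dt}\Big|_{t=0^+}\tfrac12\, d(o_t,y')^2=-\langle\log_o y,\log_o y'\rangle .
\end{equation}

We also use Ekeland's principle \cite{Eke74} in the following form. If $\Psi$ is a continuous function on a complete metric space and is bounded below, then there is a point $o$ with $\Psi(y)\ge\Psi(o)-\frac12d(o,y)$ for all $y$.

\section{Hilbert-Hadamard spaces and centers of mass}\label{sec:hhs}

This section contains all the geometry in the proof. The weights below are allowed to be negative.

\begin{lem}\label{lem:center}
Let $y_1,\dots,y_k$ be points of a Hilbert-Hadamard space $M$, and let $t_1,\dots,t_k\in\R$ satisfy $\sum t_i=1$. Then there are vectors $\xi_1,\dots,\xi_k$ in a real Hilbert space such that $\sum t_i\xi_i=0$ and
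\begin{equation}\label{eq:center}
\|\xi_i-\xi_j\|\le d(y_i,y_j)\le\|\xi_i\|+\|\xi_j\|+1\qquad\text{for all }i,j .
\end{equation}
\end{lem}

\begin{proof}
Let $\Psi(y)=\frac12\sum t_id(y,y_i)^2$. Since $\sum t_i=1$, the triangle inequality gives $\Psi(y)=\frac12d(y,y_1)^2+O(1+d(y,y_1))$, so $\Psi$ is bounded below. Choose $o$ by Ekeland's principle, and put
\[
\eta=\sum_j t_j\log_o y_j,\qquad \xi_i=\log_o y_i-\eta .
\]
Then $\sum t_i\xi_i=0$, and the first inequality in \eqref{eq:center} follows from \eqref{eq:log}. Differentiating $\Psi$ along the geodesic from $o$ to $y_i$, we get $\langle\eta,\log_o y_i\rangle\le\frac12d(o,y_i)$ from \eqref{eq:variation}. Hence
\[
\|\xi_i\|\,d(o,y_i)\ge\langle\xi_i,\log_o y_i\rangle\ge d(o,y_i)^2-\tfrac12d(o,y_i).
\]
So $\|\xi_i\|\ge d(o,y_i)-\frac12$, and the triangle inequality finishes the proof.
\end{proof}

\begin{rmk}
In a finite-dimensional Hadamard manifold one can take $o$ to be a minimum of $\Psi$. Then $\eta=0$ and $\xi_i=\log_o y_i$.
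\end{rmk}

\section{A family of Euclidean norms associated to a coarse embedding}\label{sec:norms}

In this section and the next, $\varphi\colon\Gamma\to M$ is a coarse embedding into a Hilbert-Hadamard space.

Let $L\subset E\Gamma$ be a finite subcomplex with image $\bar L\subset B\Gamma$. We regard $L$ as a subset of $\R^N$ through barycentric coordinates, adding a zero coordinate if necessary to make $N$ odd. Distinct points of $L$ in one $\Gamma$-orbit are probability vectors with disjoint supports. In particular, they are affinely independent and lie within distance $\sqrt2$ of each other.

\begin{lem}\label{lem:forms}
There is a continuous family of positive semidefinite quadratic forms $q_{b,u}$ on $\R^N$, indexed by $(b,u)\in\bar L\times\R^N$, such that
\begin{align}
q_{b,u}(x-gx)&<\ell_+(g)^2+1,\label{eq:upper}\\
q_{b,u}(u-x)+q_{b,u}(u-gx)&>\tfrac13\ell_-(g)^2-2\label{eq:lower}
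\end{align}
whenever $g\in\Gamma$ and $x,gx\in L$ lie over $b$.
\end{lem}

\begin{proof}
First fix $(b,u)$. Write the points of $L$ over $b$ as $x_i=h_ix_1$ with $h_i\in\Gamma$, for $1\le i\le k$, and put $y_i=\varphi(h_i^{-1})$. If $x_j=gx_i$, then $h_i^{-1}=h_j^{-1}g$, so
\[
\ell_-(g)\le d(y_i,y_j)\le\ell_+(g).
\]
We claim that there is an affine map $\lambda$ from $\R^N$ to a Hilbert space such that $\lambda(u)=0$ and the vectors $\xi_i=\lambda(x_i)$ satisfy \eqref{eq:center}. If $u=\sum t_ix_i$ with $\sum t_i=1$, send the $x_i$ to the vectors given by Lemma~\ref{lem:center}. Otherwise $u,x_1,\dots,x_k$ are affinely independent, and we send $u$ to $0$ and all the $x_i$ to a single vector of length $\max d(y_i,y_j)$.

The quadratic form $q(v)=\|\lambda(u+v)\|^2$ has $q(x_i-x_j)=\|\xi_i-\xi_j\|^2$ and $q(u-x_i)=\|\xi_i\|^2$. By \eqref{eq:center},
\[
q(x_i-x_j)\le d(y_i,y_j)^2\le3\big(q(u-x_i)+q(u-x_j)+1\big),
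\]
so $q$ satisfies \eqref{eq:upper} and \eqref{eq:lower} at $(b,u)$.

The same $q$ works on a neighborhood of $(b,u)$. Indeed, the pairs $(x,g)$ with $x,gx\in L$ form a compact space, and the triples $(x,g,u')$ at which $q$ violates an inequality form a closed set. Its image in $\bar L\times\R^N$ is therefore closed. Finally, both inequalities are preserved by convex combinations of forms, so a partition of unity gives the family.
\end{proof}

Let $\Gamma$ act on $E\Gamma\times\Sigma$ through the first factor. It is essential that the set $A$ in the next proposition does not depend on $L$.

\begin{prop}\label{prop:local}
For every finite $F\subset\Gamma$ and $\varepsilon>0$, there is a finite set $A\subset\Gamma$ containing $1$ with the following property. For every finite subcomplex $L\subset E\Gamma$, there are an odd $N$, a continuous map $f\colon L\times\Sigma\to S^N$ and a compact set $W\subset L\times\Sigma$ such that
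\begin{enumerate}
\item $f=*$ outside $W$, and $W\cap gW=\varnothing$ for $g\notin A$;
\item $\|f(gx,u)-f(x,u)\|\le\varepsilon$ whenever $g\in F$, $u\in\Sigma$ and $x,gx\in L$;
\item $f(x,\cdot)\colon\Sigma\to S^N$ has degree one for every $x\in L$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $R>0$ with $\pi^2(\ell_+(g)^2+3)\le\varepsilon^2R^2$ for all $g\in F$, and let
\[
A=\{g\in\Gamma:\ell_-(g)^2\le6R^2+6\}.
\]
Given $L$, take the forms of Lemma~\ref{lem:forms}. Let $Q_{b,u}\ge1$ be the positive matrix with $\|Q_{b,u}v\|^2=q_{b,u}(v)+\|v\|^2$ for all $v$. For $x\in L$ over $b$, put
\[
V(x,u)=R^{-1}Q_{b,u}(u-x).
\]
Since $\|V(x,u)\|\ge\|u-x\|/R$, this extends continuously by $V(x,\infty)=\infty$. Let $f=\kappa\circ V$ and $W=\{\|V\|\le1\}$.

If $(x,u)$ and $(gx,u)$ both lie in $W$, the left side of \eqref{eq:lower} is at most $2R^2$, so $g\in A$. This proves (1). By \eqref{eq:upper},
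\[
R^2\|V(gx,u)-V(x,u)\|^2=q_{b,u}(x-gx)+\|x-gx\|^2\le\ell_+(g)^2+3,
\]
which proves (2). The linear homotopy from $Q_{b,u}$ to $1$ deforms $V(x,\cdot)$ through proper maps to $u\mapsto(u-x)/R$, which proves (3).
\end{proof}

\section{Invariant cycles and the Hopf trace formula}\label{sec:cycles}

The map of Proposition~\ref{prop:local} is almost invariant only as long as we stay in $L\times\Sigma$. We now cut out an invariant cycle that meets its support well inside this region. The idea is to label points by the translate of $W$ they belong to, and to take a chain-level version of the set where the label agrees with the first coordinate.

We use the cap product of \cite[Section~3.3]{Hat02}. For a chain $\alpha$ and a $p$-cochain $\psi$, it evaluates $\psi$ on front faces, retains back faces, and satisfies
\begin{equation}\label{eq:cap}
\partial(\alpha\frown\psi)=(-1)^p(\partial\alpha\frown\psi-\alpha\frown\delta\psi).
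\end{equation}

\begin{prop}\label{prop:global}
For every finite $F\subset\Gamma$ and $\varepsilon>0$, there are an odd $N$, an $N$-cycle over $\Gamma$, and a compactly supported $(F,\varepsilon)$-invariant map of degree one from this cycle to $S^N$.
\end{prop}

\begin{proof}
We may assume $1\in F=F^{-1}$. Let $A$ be given by Proposition~\ref{prop:local}. Let $\Delta$ be the simplicial complex whose simplices are all nonempty finite subsets of $\Gamma$. Orient each of them, and write $\partial\rho=\sum_\sigma[\rho:\sigma]\sigma$. Let $P\subset\Delta$ be the union of the translates of the simplex $A$.

The simplices of $P$ have finite stabilizers, so its oriented chain groups are projective $\Q\Gamma$-modules. Since $E\Gamma$ is contractible, the comparison theorem of homological algebra gives an equivariant chain map
\[
s\colon C_*(P)\to C_*(E\Gamma)
\]
preserving augmentations. Choose a finite subcomplex $L_0\subset E\Gamma$ that supports $s(\sigma)$ for all $\sigma\subset A$. Apply Proposition~\ref{prop:local} to $L=FL_0$ to obtain $N$, $f$ and $W$.

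\smallskip
\noindent\emph{The labels.}
The group acts freely and cocompactly on the locally finite polyhedron $E=\Gamma L_0\times\Sigma$. The set $\bigcup_{g\notin A}gW$ is closed and disjoint from the compact set $W$. Hence, in a sufficiently fine iterated barycentric subdivision of $E$, no closed star of a vertex meets both sets. Such a subdivision comes with an invariant ordering of the vertices of each simplex.

Assign to each vertex $\nu$ a label $c(\nu)\in\Gamma$, equivariantly, so that the closed star of $\nu$ meets $c(\nu)W$ whenever it meets some translate of $W$. Then every simplex meeting $W$ has all its labels in $A$. The labels define a simplicial map $c\colon E\to\Delta$. For $\sigma\in\Delta$, let $c_\sigma$ be the pullback of the cochain dual to $\sigma$. Thus $\delta c_\sigma=\sum_\rho[\rho:\sigma]c_\rho$, and for every chain $\alpha$,
\begin{equation}\label{eq:labels}
\text{if a simplex of }\alpha\frown c_\rho\text{ meets }W\text{, then }\rho\subset A .
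\end{equation}

\smallskip
\noindent\emph{The cycle.}
Let $J\sigma$ be the subdivision of $s(\sigma)\times[\Sigma]$. The map $J\colon C_*(P)\to C_{*+N}(E)$ is equivariant and commutes with $\partial$. Define
\[
T=\sum_{\sigma\in P}(-1)^{\dim\sigma}\,J\sigma\frown c_\sigma .
\]
The terms do not depend on the chosen orientations, and $\Gamma$ permutes them with finitely many orbits. So $T$ is an invariant, locally finite $N$-chain. By \eqref{eq:cap},
\[
\partial T=\sum_{\rho\in P}J\partial\rho\frown c_\rho-\sum_{\sigma\in P}J\sigma\frown\delta c_\sigma
=-\sum_{\sigma\in P,\ \rho\notin P}[\rho:\sigma]\,J\sigma\frown c_\rho .
\]
By \eqref{eq:labels}, the support of $\partial T$ misses $W$.

Let $E'\subset E$ be the union of the closed $N$-simplices occurring in the terms of $T$. By \eqref{eq:labels}, those that meet $W$ come from terms with $\sigma\subset A$, and so lie in $L_0\times\Sigma$. Define $f'\colon E'\to S^N$ to be $f$ on $E'\cap W$ and $*$ elsewhere. On each closed $N$-simplex it is either the restriction of $f$ or constant, so it is continuous.

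The map $f'$ is $(F,\varepsilon)$-invariant. Indeed, let $g\in F$ and $\zeta\in E'$. If neither $\zeta$ nor $g\zeta$ lies in $W$, both are sent to $*$. Otherwise one of them lies in $L_0\times\Sigma$, so both lie in $L\times\Sigma$, and Proposition~\ref{prop:local}(2) applies.

Now glue two copies of $E'$ along the support of $\partial T$. The difference of the two copies of $T$ makes this an $N$-cycle over $\Gamma$. Extend $f'$ by $*$ on the second copy. It remains compactly supported and $(F,\varepsilon)$-invariant.

\smallskip
\noindent\emph{The degree.}
Pull back by $f$ a singular cocycle representing the fundamental class of $H^N(S^N,*)$. This gives a simplicial cocycle $\omega$ on $L_0\times\Sigma$ that vanishes on simplices missing $W$. Define a linear self-map $\Phi$ of the chain complex $C_*(A)$ of the simplex $A$ by
\[
\Phi(\sigma)=\sum_{\rho\subset A,\ \dim\rho=\dim\sigma}\omega(J\sigma\frown c_\rho)\,\rho .
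\]
By \eqref{eq:labels},
\[
\deg f'=\sum_{\sigma\subset A}(-1)^{\dim\sigma}\omega(J\sigma\frown c_\sigma)=\sum_p(-1)^p\operatorname{Tr}\big(\Phi|_{C_p(A)}\big).
\]
Let $\sigma,\tau\subset A$ with $\dim\tau=\dim\sigma-1$. Since $\omega$ vanishes on $\partial(J\sigma\frown c_\tau)$, formula \eqref{eq:cap} gives
\[
\omega(J\partial\sigma\frown c_\tau)=\sum_\rho[\rho:\tau]\,\omega(J\sigma\frown c_\rho),
\]
and only $\rho\subset A$ contribute. This says that $\Phi\partial=\partial\Phi$. If $\sigma$ is a vertex, the coefficients of $\Phi(\sigma)$ add up to $\omega(s(\sigma)\times[\Sigma])$, which is $1$ by Proposition~\ref{prop:local}(3). So $\Phi$ induces the identity on $H_*(A)=H_0(A)=\Q$. By the Hopf trace formula, the alternating sum of traces on chains equals that on homology. Hence $\deg f'=1$.
\end{proof}

\section{The $K$-theory class of an almost invariant map}\label{sec:K}

In this section $\Gamma$ is arbitrary. We fix a finite subcomplex $X\subset B\Gamma$ and keep the notation of Construction~\ref{constr:assembly}.

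\begin{constr}\label{constr:theta}
Let $(\tZ,T)$ be an $N$-cycle over $\Gamma$ with $N$ odd, and let $f\colon\tZ\to S^N$ be compactly supported and $(F_X,\frac12)$-invariant. Put
\[
D=C_0(\tZ,\Mat_r(\C))\rtimes_{\mathrm r}\Gamma,\qquad U=\beta\circ f\in1+D,\qquad Y=(\tX\times\tZ)/\Gamma .
\]
The element $w(\tx)Uw(\tx)^*$ is the function
\[
\zeta\longmapsto\bar U(\tx,\zeta)=\sum_i\chi_i(x)^2\,U\big(g_i(\tx)^{-1}\zeta\big).
\]
If $\chi_i(x)\neq0$, then $\bar U(\tx,\zeta)$ is within $\frac12$ of the unitary $U(g_i(\tx)^{-1}\zeta)$. So $\bar U$ is invertible and $\|\bar U^{-1}\|\le2$. It descends to $Y$, where it equals $1$ outside a compact set, and thus defines a class in $K^1(Y)$.

Since $ww^*=1$, the formula $\iota(\phi)(x)=w(\tx)^*\phi(\tx,\cdot)\,w(\tx)$ defines a $*$-homomorphism
\[
\iota\colon C_0(Y,\Mat_r(\C))\to\Mat_l(C(X)\otimes D).
\]
It does not depend on the lift $\tx$, and it is $C(X\times Z)$-linear. We set
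\[
\Theta(f)=\iota_*[\bar U]=[1+e(U-1)e]\in K_1(C(X)\otimes D)\cong K^1(X\times Z).
\]
\end{constr}

For $a\in H^*(B\Gamma)$, write $a_X$ and $a_Z$ for its pullbacks to $X$ and $Z$ under the classifying maps.

\begin{lem}\label{lem:theta}
The class $\theta=\ch\Theta(f)$ has the following properties.
\begin{enumerate}
\item If $\deg f\ne0$, then $\theta|_{\{x\}\times Z}\ne0$ for every $x\in X$.
\item $(a_X\times1)\,\theta=(1\times a_Z)\,\theta$ for every $a\in H^*(B\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $i$ with $\chi_i(x)\ne0$, and let $\tx=s_i(x)$. Then $\bar U(\tx,\cdot)$ is linearly homotopic to $U$ through invertibles, and conjugation by the isometry $w(\tx)^*$ does not change $K$-theory classes. So $\Theta(f)|_{\{x\}\times Z}$ is the transfer of $[U]\in K^1(\tZ)$.

By a compactly supported homotopy, we can make $f$ constant on the $(N-1)$-skeleton. Then $[U]$ is the finite sum $\sum n_\tau\beta_\tau$, where $n_\tau$ is the degree of $f$ on the $N$-cell $\tau$ and $\beta_\tau$ is the Bott class of the open cell. Each open cell embeds into $Z$, so the transfer of $\beta_\tau$ is the Bott class of its image. Hence $\theta|_{\{x\}\times Z}$ takes the value $\pm\deg f$ on the cycle of $Z$ that lifts to $T$.

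(2) The maps $Y\to X\to B\Gamma$ and $Y\to Z\to B\Gamma$ both classify the bundle $\tX\times\tZ\to Y$, so they are homotopic. Therefore the class
\[
\alpha=\ch^{-1}(a_X\times1-1\times a_Z)\in K^*(X\times Z)\otimes\Q
\]
pulls back to zero on every finite subcomplex of $Y$. As $\bar U-1$ has compact support, $\alpha\cdot[\bar U]=0$. The map $\iota_*$ is $K^*(X\times Z)$-linear, so $\alpha\cdot\Theta(f)=0$.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $f_n\colon\tZ_n\to S^{N_n}$ be maps as in Construction~\ref{constr:theta} such that
\[
\lim_{n\to\infty}\ \sup_{\zeta\in\tZ_n}\|f_n(g\zeta)-f_n(\zeta)\|=0\qquad\text{for every }g\in\Gamma .
\]
If $z\in K_j(X)$ satisfies $[e]/z=0$ in $K_j(\Cr)$, then $\Theta(f_n)/z=0$ for all large $n$.
\end{lem}

\begin{proof}
Let $D_n$ and $U_n$ be associated to $f_n$, and put $\mathcal D=\prod D_n/\bigoplus D_n$. The algebra $\Cr$ acts by multipliers on each $D_n$, hence on $\prod D_n$ and on $\mathcal D$. The unitary $U_\infty\in1+\mathcal D$ defined by $(U_n)$ commutes with $\Gamma$, and so with $\Cr$. We obtain a $*$-homomorphism
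\[
\psi\colon\Cr\otimes C_0(S^1\setminus\{1\})\to\mathcal D,\qquad a\otimes\phi\mapsto a\,\phi(U_\infty).
\]

The elements $1+e(U_n-1)e=1-e+w^*\bar U_nw$ have inverses of norm at most $2$. Together they define a class $\Xi\in K_1(C(X)\otimes\prod D_n)$. Its image in $K_1(C(X)\otimes\mathcal D)$ is
\[
[1+e(U_\infty-1)]=(\id\otimes\psi)_*([e]\times[t]),
\]
where $t$ is the identity function on $S^1\subset\C$. By naturality, the image of $\Xi/z$ in $K_*(\mathcal D)$ is $\pm\psi_*(([e]/z)\times[t])=0$. By exactness, $\Xi/z$ comes from $K_*(\bigoplus D_n)=\bigoplus K_*(D_n)$. So its image in $K_*(D_n)$, which is $\Theta(f_n)/z$, vanishes for large $n$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
Suppose that \eqref{eq:assembly} is not injective. After passing to a multiple, we find $z\in K_j(B\Gamma)$ with $\ch z\ne0$ whose image in $K_j(\Cr)$ is zero. Let $k$ be the highest degree in which $\ch z$ has a nonzero component, and choose $a\in H^k(B\Gamma)$ with $\langle a,\ch z\rangle=1$.

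Represent $z$ on a connected finite subcomplex $X\subset B\Gamma$. Enlarging $X$, we may assume that $h=\ch z\in H_*(X)$ also has no component of degree greater than $k$. Fix $x\in X$. Then
\[
\langle a_X\,b,h\rangle=b|_{\{x\}}\in\Q\qquad\text{for all }b\in H^*(X).
\]

Apply Proposition~\ref{prop:global} with $\varepsilon\to0$ and with finite sets increasing to $\Gamma$. By Lemma~\ref{lem:vanish}, one of the resulting maps $f\colon\tZ\to S^N$ of degree one satisfies $\Theta(f)/z=0$. Thus $\theta=\ch\Theta(f)$ satisfies $(h\otimes\id)(\theta)=0$. By Lemma~\ref{lem:theta}(2),
\begin{align*}
\theta|_{\{x\}\times Z}&=(h\otimes\id)\big((a_X\times1)\,\theta\big)
=(h\otimes\id)\big((1\times a_Z)\,\theta\big)\\
&=(-1)^{jk}\,a_Z\cdot(h\otimes\id)(\theta)=0 .
\end{align*}
This contradicts Lemma~\ref{lem:theta}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $y\in M$, the orbit map $\varphi(g)=gy$ has $\ell_+(g)=\ell_-(g)=d(y,gy)$. It is a coarse embedding because the action is proper, so Theorem~\ref{thm:coarse} applies.
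\end{proof}

\begin{thebibliography}{GWWY24}

\bibitem[AAS20]{AAS20} P.~Antonini, S.~Azzali and G.~Skandalis. The Baum-Connes conjecture localised at the unit element of a discrete group. \emph{Compos. Math.}, 156(12):2536--2559, 2020.

\bibitem[ABS64]{ABS64} M.~F. Atiyah, R.~Bott and A.~Shapiro. Clifford modules. \emph{Topology}, 3(suppl.~1):3--38, 1964.

\bibitem[BH99]{BH99} M.~R. Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[Bla98]{Bla98} B.~Blackadar. \emph{$K$-theory for operator algebras}. Second edition, Cambridge University Press, 1998.

\bibitem[CGM93]{CGM93} A.~Connes, M.~Gromov and H.~Moscovici. Group cohomology with Lipschitz control and higher signatures. \emph{Geom. Funct. Anal.}, 3(1):1--78, 1993.

\bibitem[CH90]{CH90} A.~Connes and N.~Higson. D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 311(2):101--106, 1990.

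\bibitem[Dra04]{Dra04} A.~Dranishnikov. Lipschitz cohomology, Novikov conjecture, and expanders. \emph{Tr. Mat. Inst. Steklova}, 247:59--73, 2004.

\bibitem[Eke74]{Eke74} I.~Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.}, 47:324--353, 1974.

\bibitem[GHT00]{GHT00} E.~Guentner, N.~Higson and J.~Trout. Equivariant $E$-theory for $C^*$-algebras. \emph{Mem. Amer. Math. Soc.}, 148(703), 2000.

\bibitem[GL83]{GL83} M.~Gromov and H.~B. Lawson. Positive scalar curvature and the Dirac operator on complete Riemannian manifolds. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 58:83--196, 1983.

\bibitem[Gre77]{Gre77} P.~Green. $C^*$-algebras of transformation groups with smooth orbit space. \emph{Pacific J. Math.}, 72(1):71--97, 1977.

\bibitem[GWWY24]{GWWY24} L.~Guo, Q.~Wang, J.~Wu and G.~Yu. Hilbert-Hadamard spaces and the equivariant coarse Novikov conjecture. Preprint, 2024.

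\bibitem[GWXY23]{GWXY23} S.~Gong, J.~Wu, Z.~Xie and G.~Yu. The Novikov conjecture, the group of diffeomorphisms and continuous fields of Hilbert-Hadamard spaces. arXiv:2310.01219, 2023.

\bibitem[GWY21]{GWY21} S.~Gong, J.~Wu and G.~Yu. The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert-Hadamard spaces. \emph{Geom. Funct. Anal.}, 31:206--267, 2021. arXiv:1811.02086.

\bibitem[Hat02]{Hat02} A.~Hatcher. \emph{Algebraic topology}. Cambridge University Press, 2002.

\bibitem[HK01]{HK01} N.~Higson and G.~Kasparov. $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space. \emph{Invent. Math.}, 144(1):23--74, 2001.

\bibitem[HS06]{HS06} B.~Hanke and T.~Schick. Enlargeability and index theory. \emph{J. Differential Geom.}, 74(2):293--320, 2006.

\bibitem[IN05]{IN05} H.~Izeki and S.~Nayatani. Combinatorial harmonic maps and discrete-group actions on Hadamard spaces. \emph{Geom. Dedicata}, 114:147--188, 2005.

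\bibitem[Kas88]{Kas88} G.~Kasparov. Equivariant $KK$-theory and the Novikov conjecture. \emph{Invent. Math.}, 91(1):147--201, 1988.

\bibitem[KY12]{KY12} G.~Kasparov and G.~Yu. The Novikov conjecture and geometry of Banach spaces. \emph{Geom. Topol.}, 16(3):1859--1880, 2012.

\bibitem[Lan15]{Lan15} M.~Land. The analytical assembly map and index theory. \emph{J. Noncommut. Geom.}, 9(2):603--619, 2015.

\bibitem[LT26]{LT26} D.~Luo and G.~Tian. Rational injectivity in equivariant $KK$-theory. arXiv:2610.31174, 2026.

\bibitem[STY02]{STY02} G.~Skandalis, J.-L. Tu and G.~Yu. The coarse Baum-Connes conjecture and groupoids. \emph{Topology}, 41(4):807--834, 2002.

\bibitem[TY26]{TY26} G.~Tian and G.~Yu. Embedding complexity into the universal Banach space and the strong Novikov conjecture. arXiv:2605.12930, 2026.

\bibitem[Yu00]{Yu00} G.~Yu. The coarse Baum-Connes conjecture for spaces which admit a uniform embedding into Hilbert space. \emph{Invent. Math.}, 139(1):201--240, 2000.

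\end{thebibliography}

\end{document}
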